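\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Alph{mainThm}}
\theoremstyle{remark}
\newtheorem{Eg}[subsubsection]{Example}
\newtheorem{Rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathscr{#1}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\an}{\mathrm{an}}
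\newcommand{\tor}{\mathrm{tor}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\gmhat}{\widehat{\mathbb{G}}_m}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Exp}{Exp}

\title[Maass--Shimura operators on Hodge--Tate fibers]{$p$-adic Maass--Shimura operators on the fibers of the Hodge--Tate period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any Shimura variety, any prime $p$ and any fiber of the Hodge--Tate period map, we extend an explicit algebra of Maass--Shimura operators to the $p$-adic automorphic forms on that fiber. We integrate its rank one operators to an action of a $p$-divisible formal group. We interpolate its operators of every rank by algebras of locally analytic functions, which also act on nearly overconvergent forms. Conversely, no other Maass--Shimura operator can be integrated, and on a quasi-compact fiber no other one is even $p$-adically continuous. This extends the main theorem of Graham, van Hoften and Howe, which concerns the $\mu$-ordinary locus of a Shimura variety of Hodge type at an odd hyperspecial prime.
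\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
On $p$-adic modular forms the Maass--Shimura operator becomes $q\frac{d}{dq}$, and many $p$-adic $L$-functions are built from its $p$-adic powers. Howe \cite{Howe} explained these powers geometrically: the operator is the derivative of an action of $\gmhat$ on the Igusa tower, so any continuous function on $\zp$ can be applied to it. Following Andreatta--Iovita \cite{AI}, it was shown in \cite{GPRJ} that the locally analytic functions preserve nearly overconvergent forms. Related constructions appear in \cite{LZZ} for Shimura curves and in \cite{EFMV,EM} for unitary groups.

The closest earlier work is that of Graham, van Hoften and Howe \cite{GHH}. They consider the $\mu$-ordinary Mantovan Igusa variety of a Shimura variety of Hodge type, at an odd prime of hyperspecial level. An algebra $(\Sym\mf u_\mu)^N$ of Maass--Shimura operators acts on its functions. Their main result \cite[Theorem A]{GHH} integrates $\mf u_\mu^N$ to a formal group action, and so interpolates the subalgebra $\Sym(\mf u_\mu^N)$. They extend the interpolation to nearly overconvergent forms in the ordinary case, and conjecture this in general. The derivative computation in \cite[\S4.1]{GHH} also applies to certain lifts over $\breve{\mathbb Z}_p$ in other Newton strata. The proofs rest on the Dieudonn\'e theory of the universal abelian scheme.

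Here we remove the hypotheses on the type of the Shimura datum, on the prime and on the level, and we replace the $\mu$-ordinary Igusa variety by an arbitrary fiber of the Hodge--Tate period map. In this generality we determine which operators can be integrated and which can be interpolated. We use neither abelian varieties nor integral models.

\subsection{Main results}
Let $(\mathsf G,\mathsf X)$ be a Shimura datum\footnote{So that the de Rham torsor exists, we make the usual normalization that the center of $\mathsf G$ has the same split rank over $\mathbb Q$ and $\mathbb R$. This is automatic in Hodge type. In general one first passes to the quotient $\mathsf G^c$ of \cite{DLLZ}.} and let $p$ be any prime. Put $G=\mathsf G_{\qp}$ and $C=\mathbb C_p$. Fix an embedding of the reflex field in $C$, a Hodge cocharacter $\mu$ over $\overline{\mathbb Q}_p$, and a neat level away from $p$. For $K\subset G(\qp)$ compact open, let $X_K$ be the adic Shimura variety over $C$ and let $\PP_K\to X_K$ be the de Rham $P_{\mu^{-1}}$-torsor. The Lie algebra $\mf g$ acts on $\PP_K$ by vector fields. Writing $\mf u=\mf u_{\mu,C}$, the \emph{algebraic Maass--Shimura operators} are the elements of $\Sym\mf u$.

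\subsubsection{}
Let $\pi_{\HT}\colon X_\infty=\varprojlim X_K\to\Fl=G/P_\mu$ be the Hodge--Tate period map. Let $X^\circ$ be either $X_\infty$ or a quasi-compact $G(\qp)$-stable open subspace, such as the good reduction locus in Hodge type. Take any point $y=g_0P_\mu\in\Fl(C)$ and put
\[
\Ig=X^\circ\cap\pi_{\HT}^{-1}(y).
\]
Let $W\subset G$ be any unipotent $\qp$-subgroup fixing $y$, with Lie algebra $\mf w$, and let $J\subset W(\qp)$ be compact open. Then $J\backslash\Ig$ plays the role of the Mantovan Igusa variety. Define
\[
N=\operatorname{im}\bigl(g_0^{-1}W_Cg_0\to P_\mu/U_\mu=M_\mu\bigr),\qquad
\mf a=\{v\in\mf u:\Ad(g_0)v\in\mf w_C\}.
\]
Put $\iota=-\Ad(g_0)\colon\mf a\to\mf w_C$, and let $\gamma\colon\mf w_C^*\to\mf a^*$ be its dual.

Our space of $p$-adic automorphic forms is $\ms V=\OO(\Ig)^J$, with the topology of uniform convergence on quasi-compact sets. Let $\ms V^\circ$ be the subring of functions bounded by $1$. The nearly holomorphic forms of level $J$ make up the ring $\ms A=\varinjlim_{K\supset J}\OO^{\mathrm{alg}}(\PP_K)^N$. For $K\supset J$ we construct a map $J\backslash\Ig\to\PP_K/N$ generalizing the unit root splitting. It induces a restriction map $\ms A\to\ms V$. The germs of functions along its image form the space $\ms N_K^\dagger$ of nearly overconvergent forms, see \S\ref{Sec:NOC}.

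\begin{mainThm}\label{ThmA}
Let $\mf c\subset\mf w$ be the smallest $\qp$-subspace with $\iota(\mf a^N)\subset\mf c_C$. There is a $p$-divisible formal group $\mc H$ over $\OO_C$ with Tate module $\mf c\cap\log J$ and with $\Lie\mc H[\frac1p]=\mf a^N$, for which the following hold.
\begin{enumerate}
\item The generic fiber $H$ has a unique action on $J\backslash\Ig$ whose derivative makes $\ms A\to\ms V$ equivariant for the Maass--Shimura operators in $\mf a^N$. This action is semilinear for the elements of $G(\qp)$ that fix $y$ and normalize $J$.
\item It induces an action of $\mc H$ on $\Spf\ms V^\circ$. Hence the action of $\Sym\Lie\mc H$ on $\ms V^\circ$ extends to a continuous action of $\OO(T_p\mc H^\vee)$.
\end{enumerate}
\end{mainThm}

\subsubsection{}
The algebra $R=(\Sym\mf a)^N$ can be larger than $\Sym(\mf a^N)$. To interpolate it, choose a lattice $\Lambda\subset\mf w$ with $\exp\Lambda\subset J$. View a tuple $\bD=(D_1,\dots,D_r)$ in $R$ as a polynomial map $\mf a^*\to C^r$, and consider the compact set
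\[
\Sigma=\bD(\gamma(\Lambda^*))\subset C^r .
\]
Let $\OO^{\la}(\Sigma)$ be the algebra of germs of analytic functions along $\Sigma$.

\begin{mainThm}\label{ThmB}
The algebra $R$ acts continuously on $\ms V$, compatibly with restriction from $\ms A$ and from $\ms N_K^\dagger$. For every tuple $\bD$ in $R$:
\begin{enumerate}
\item The action of polynomials in $\bD$ on $\ms V$ extends uniquely to a continuous algebra action of $\OO^{\la}(\Sigma)$.
\item Locally constant functions act through Hecke operators in $C[J\backslash W(\qp)/J]$. If $J=\exp\Lambda$ and $\Ig\ne\emptyset$, they act faithfully, so that $\Sigma$ cannot be replaced by a smaller compact set.
\item The action of polynomials in $\bD$ on $\ms N_K^\dagger$ also extends by continuity to $\OO^{\la}(\Sigma)$, compatibly with $\ms N_K^\dagger\to\ms V$.
\end{enumerate}
\end{mainThm}

In particular, extending a locally analytic character $\kappa$ of $\OO_C^\times$ by zero defines a $p$-depleted power $D^\kappa$ of every $D\in R$. Both theorems reach every operator that they could reach.

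\begin{mainThm}\label{ThmC}
Suppose that $\Ig\neq\emptyset$.
\begin{enumerate}
\item Suppose that a rigid analytic group acts on $J\backslash\Ig$, and that $\ms A\to\ms V$ intertwines $v\in\mf u^N$ with an element of its Lie algebra. Then $v\in\mf a^N$.
\item Suppose that $\Ig$ is quasi-compact. An operator $D\in(\Sym\mf u)^N$ is bounded on $\ms A$ for the supremum seminorm of $\Ig$ if and only if $D\in R$.
\end{enumerate}
\end{mainThm}

\begin{Eg}
In the setting of \cite{GHH}, take the good reduction locus, $y=P_\mu$, $W=U_{\overline\mu}$ and $J=\mc U_{\overline\mu}(\zp)$. Then $\mf a=\mf u$. By \cite[\S3.7]{GHH}, the space $J\backslash\Ig$ is the generic fiber of the Mantovan Igusa variety, up to a canonical compactification which does not change functions. Their de Rham frame comes from the constant $p$-divisible group $\mathbb X^{\mathrm{can}}$, so it is ours when $g_0$ is the period of $\mathbb X^{\mathrm{can}}$ (cf.\ \cite[\S4.4]{GHH}). By uniqueness, Theorem \ref{ThmA} recovers their action over $C$. If $\bD$ is a basis of $\mf u^N$ and $\Lambda\supset\mf c\cap\log J$, then Theorem \ref{ThmB}(3) is \cite[Conjecture 6.4.2]{GHH} with coefficients in $C$.
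\end{Eg}

\begin{Eg}
Suppose that $\Fl=\mathbb P^{n-1}$, with $G$ acting through $\mathrm{PGL}_n$. Let $V_y\subset\qp^n$ be the smallest subspace whose $C$-span contains the line $y$. Its dimension $h$ can be any of $1,\dots,n$. For $W=\operatorname{Hom}(\qp^n/V_y,V_y)$ we get $\dim\mf a=n-h$, and $\mc H$ is isogenous to a product of $n-h$ one-dimensional groups of height $h$. The point $y$ need not be defined over a discretely valued field.
\end{Eg}

\begin{Eg}
Let $\mathsf G$ come from a group of type $E_7$ over a totally real field of degree $d>1$. Suppose that this group is noncompact at exactly one real place, and that there is a unique place above $p$, at which it splits. The place may be ramified, and $p=2$ is allowed. For the $\mu$-ordinary point $y$, the group $\mc H$ is isogenous to a product of $27$ Lubin--Tate groups of height $d$, and all of $\Sym\mf u$ is interpolated.
\end{Eg}

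\begin{Rem}
The fiber in the last example is nonempty. Indeed, let $X_K$ be proper and let $\nu$ be a cocharacter over $\qp$. The image of $\pi_{\HT}$ is closed and $G(\qp)$-stable, so it contains a $C$-point $y_1$ of the open $P_{\nu^{-1}}$-orbit. It then contains $\lim\nu(p^{-m})y_1$, which is fixed by $U_\nu$.
\end{Rem}

\begin{Rem}
We work over $C$ throughout, because $y$ can be transcendental. In particular we do not construct models of $\mc H$ over discretely valued rings, as \cite{GHH} does in its setting.
\end{Rem}

\subsection{Sketch of proof}
The vector fields in $\mf u$ can always be integrated for a short time. We show that parallel transport along this flow has coefficients in $\BB_e$, on a ball whose radius is uniform up to the toroidal boundary. For this we apply Shimizu's monodromy theorem \cite{Shimizu} over the Shilov boundary and then use a maximum principle. Testing on the Shilov boundary is an idea of \cite{BC} and \cite{Shimizu}, and the statement is close in spirit to the descent of de Rham bundles in \cite{ABLRS,Hauck}.

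As in Dwork's trick, a contracting Hecke operator then prolongs the flow of $\mf a$ indefinitely. The result is an action on $\Ig$ of a nilpotent group $\tW$. This is a subgroup of one of the groups $\widetilde G_b$ of \cite{FS}, whose action is known for abelian type from the theory of Igusa stacks \cite{DvHKZ}. Our construction displays the derivative of the action, and it spreads out to neighborhoods of $\Ig$.

Theorem \ref{ThmB} is thereby reduced to one estimate on the rigid space $J\backslash\tW$. Kirillov's orbit method reduces this estimate to the Cauchy inequality. For Theorem \ref{ThmC} we show that a bounded operator produces a disc with monodromy in $J$, and that all such discs are tangent to $\mf a$.

\subsection{Outline}
Section \ref{Sec:Prelim} contains two lemmas on period sheaves, which \S\ref{Sec:Shimura} applies to parallel transport. Theorem \ref{ThmA} is proved in \S\ref{Sec:Operators}, Theorem \ref{ThmB} in \S\S\ref{Sec:Orbit}--\ref{Sec:NOC}, and Theorem \ref{ThmC} in \S\ref{Sec:Optimal}.

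\subsection{Notation and conventions}
For a cocharacter $\nu$ we write $P_\nu=M_\nu U_\nu$ for the parabolic on which $\nu$ has nonnegative weights. We normalize $\mu$ as in \cite{GHH} and put $P=P_{\mu^{-1}}$, so that $\mf g_C=\mf u\oplus\mf p$. On $\PP_\infty=\varprojlim\PP_K$, the group $G(\qp)$ acts on the left and $P$ on the right. A \emph{ball} is a closed polydisc centered at $0$ with radius in $p^{\mathbb Z}$. A \emph{geometric point} is a map from $\Spa(C',\OO_{C'})$, with $C'$ complete and algebraically closed.

\section{Preliminaries}\label{Sec:Prelim}
We recall the perfectoid geometry that we need, and give two criteria for a period to lie in $\BB_e$.

\subsection{Diamonds and period sheaves}

\subsubsection{}\label{sss:diamonds}
We identify smooth rigid spaces with their diamonds \cite[Proposition 10.2.3]{Berkeley}, and write $\OO$ for the completed structure sheaf. Maps to a separated diamond are determined by their effect on geometric points. If $Y$ is a smooth affinoid and $S$ is affinoid perfectoid over $C$, then $\OO(Y\times S)=\OO(Y)\widehat\otimes_C\OO(S)$. This follows by computing with toric towers over $Y$, since $\widehat\otimes_C$ is exact.

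\subsubsection{}
Write $\BB^+=\BB_{\dR}^+$, $\BB=\BB_{\dR}$ and $\theta\colon\BB^+\to\OO$. Fix a basis of $\zp(1)$, and let $t$ be the corresponding generator of $\ker\theta$. We have the fundamental exact sequence of pro-\'etale sheaves
\begin{equation}\label{eq:fund}
0\to\underline{\qp}\to\BB_e\to\BB/\BB^+\to0 .
\end{equation}
The sheaf $t\BB_e\cap\BB^+$ is the universal cover of the generic fiber of $\gmhat$, see \cite[\S II.2]{FS}. The covering map $\Exp$ has kernel $\zp t$ and satisfies $\log\circ\Exp=\theta$.

\subsection{Two criteria}

\begin{Lem}\label{Lem:max}
Let $Y$ be a smooth affinoid over a finite extension of $\qp$. Let $S$ be an affinoid perfectoid over $C$ which is the completed limit of a tower of normal affinoids finite over $Y$, all of whose components dominate components of $Y$. If $b\in\BB(S)$ lies in $\BB_e$ at every geometric point above the Shilov boundary of $Y$, then $b\in\BB_e(S)$.
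\end{Lem}

\begin{proof}
The lifts of $b\bmod\BB^+$ to $\BB_e$ form a $\qp$-torsor. By quasi-compactness it reduces to a compact subgroup, so it is trivial on a pro-finite \'etale cover of $S$. This cover comes from a tower of the same kind. Passing to it and subtracting a lift, we may assume that $b\in\BB^+(S)$. Then $b$ takes values in $\qp$ on the set $\Gamma$ of points above the Shilov boundary. After scaling we may assume that $|\theta(b)|\le1$.

The supremum norm on $\OO(S)$ can be computed on $\Gamma$, because this is so at each finite layer. Hence $\bigl|\binom{\theta(b)}{n}\bigr|\le1$ on $S$ for all $n$. At any geometric point, $(1+T)^{\theta(b)}-1$ is therefore an endomorphism of $\gmhat$ over $\OO_{C'}$, so the value of $\theta(b)$ lies in $\zp$. Thus $\theta(b)$ is a section of $\underline{\zp}$. After subtracting it, $b$ vanishes on $\Gamma$. If $b\in t^k\BB^+(S)$, then $\theta(t^{-k}b)$ vanishes on $\Gamma$ and so is zero. By induction $b=0$.
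\end{proof}

\begin{Lem}\label{Lem:Shimizu}
Let $L'/\qp$ be a complete discretely valued field with perfect residue field, and let $\mathbb L$ be a de Rham $\zp$-local system on a ball over $L'$. Let $\tau$ be a horizontal section of $D_{\dR}(\mathbb L)$ such that $\tau(0)$ is a Galois invariant vector of $\mathbb L_0[\frac1p]$. View $\tau$ as a section of $\mathbb L\otimes\BB$. Then it lies in $\mathbb L\otimes\BB_e$ at every geometric point of some smaller ball.
\end{Lem}

\begin{proof}
Shimizu's theorem \cite[\S\S7, 9]{Shimizu} says that, after a finite extension of $L'$, the local system is horizontal semistable on a connected affinoid neighborhood $\Spa A$ of $0$. That is, $D=(\mathbb L\otimes B_{\mathrm{st}}^\nabla(A^\circ))^{\pi_1}$ has dimension $\operatorname{rk}\mathbb L$ over the maximal unramified subfield $L_0'$, and $D\otimes_{L_0'}L'$ is the space of horizontal sections of $D_{\dR}(\mathbb L)$.

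A horizontal section is determined by its value at $0$. So the specialization $D\to D_{\mathrm{st}}(\mathbb L_0)$ is injective, hence bijective. It commutes with Frobenius and monodromy. Therefore $\tau$ lies in $D$, is fixed by Frobenius and is killed by monodromy. At a geometric point these two conditions cut out $B_e$ in $B_{\mathrm{st}}$.
\end{proof}

\section{Shimura varieties and period maps}\label{Sec:Shimura}
In \S\ref{sub:torsor} we recall the algebraic Maass--Shimura operators. In \S\ref{sub:xi} we lift $\pi_{\HT}$ to the de Rham torsor, and in \S\ref{sub:transport} we compute how this lift varies along the flow of $\mf u$. The spaces and bundles at finite level are defined over a finite extension $L$ of $\qp$, which we enlarge freely.

\subsection{The de Rham torsor}\label{sub:torsor}

\subsubsection{}
A representation $V$ of $G$ gives a local system $\mathbb V$ and a filtered bundle with connection $V_{\dR}$ on $X_K$. The torsor $\PP_K$ classifies tensor compatible frames $\phi\colon V\otimes\OO\to V_{\dR}$ carrying the filtration of $\mu^{-1}$ to the Hodge filtration. Define a $\mf g$-valued one-form on $\PP_K$ by $\nabla\phi=\phi\,\omega$. It is invariant under Hecke operators, and $q\in P$ pulls it back to $\Ad(q^{-1})\omega$.

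Over $\mathbb C$, the torsor is uniformized by an open subset of $\mathsf G(\mathbb C)$, and $\omega$ is the Maurer--Cartan form. So $\omega$ trivializes the tangent bundle. The vector fields $\partial_v$ defined by $\omega(\partial_v)=v$ give an action of $\mf g$, and $\mc L_{\partial_v}\omega=-[v,\omega]$. This description of the Maass--Shimura operators is that of \cite[\S\S3.2--3.3]{GHH}.

\begin{Lem}\label{Lem:qaff}
The algebraic variety $\PP_K/N$ is quasi-affine.
\end{Lem}

\begin{proof}
As $N$ is unipotent, $P/N$ is quasi-affine, and hence so is the morphism from $\PP_K/N$ to the Shimura variety. The canonical bundle of the latter is ample by Baily--Borel. It comes from a character of $P$, which is trivial on $N$. So the structure sheaf of $\PP_K/N$ is ample.
\end{proof}

\subsubsection{}
Fix a level $K_0\supset J$ and a smooth projective toroidal compactification $X^{\tor}$ of $X_{K_0}$ with normal crossings boundary. The torsor has a canonical extension $\PP^{\tor}$, and $\omega$ trivializes its logarithmic tangent bundle \cite{Mumford,Harris}. Thus the $\partial_v$ extend to vector fields tangent to the boundary.

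By \cite[\S\S3.2, 5.2, 5.3]{DLLZ} (see also \cite[\S\S2.2, 4]{RC}), there are isomorphisms
\begin{equation}\label{eq:comp}
V_{\dR}\otimes\OO\BB_{\dR,\log}\simeq\mathbb V\otimes\OO\BB_{\dR,\log}
\end{equation}
on the pro-Kummer \'etale site of $X^{\tor}$. They respect connections, filtrations and tensor products, and over the interior they respect Hecke operators.

\subsection{The period map of the torsor}\label{sub:xi}

\subsubsection{}\label{sss:F}
Put $G^+=G(\BB^+)$ and $G^{++}=\ker(G^+\to G^{\an})$. Then $G^{\an}$ acts on the right of $G(\BB)/G^{++}$. Since $\mu$ is minuscule, we have $\mu(t)^{-1}G^{++}\mu(t)\subset G^+$, and
\[
\mc F:=G^+\mu(t)^{-1}/G^{++}\longrightarrow\Fl,\qquad g\mu(t)^{-1}\mapsto\theta(g)P_\mu,
\]
is a $P$-torsor. An element of $G(\BB_e)$ which carries a point of $\mc F$ to a point of $\mc F$ lies in $G^+$. By \eqref{eq:fund}, it then lies in $\underline{G(\qp)}$.

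\subsubsection{}
We use the lattice which underlies the construction of $\pi_{\HT}$ in \cite{CS,RC}. Locally $\OO\BB^+_{\dR,\log}$ is a power series ring over $\BB^+$, and setting the variables to zero gives a filtered retraction $\OO\BB_{\dR,\log}\to\BB$, see \cite[\S2.3]{DLLZ}. So $\mathbb M_0=(V_{\dR}\otimes\OO\BB^+_{\dR,\log})^{\nabla=0}$ is a $\BB^+$-lattice in $\mathbb V\otimes\BB$, with $\mathbb M_0/t=V_{\dR}\otimes\OO$.

A point of $\PP_\infty$ trivializes $\mathbb V$ and gives a frame of $\mathbb M_0/t$. Lifting this frame to $\mathbb M_0$ yields a well defined point of $G(\BB)/G^{++}$. Applying the retraction to the filtered isomorphism \eqref{eq:comp} shows that this point lies in $\mc F$. We obtain a map
\[
\xi\colon\PP_\infty\to\mc F,\qquad \xi(kzq)=k\,\xi(z)\,q\quad(k\in G(\qp),\ q\in P),
\]
which covers $\pi_{\HT}$.

\begin{Lem}\label{Lem:bounded}
Let $S\to\mc F$ be a map from an affinoid perfectoid. The preimage under $\xi$ of its image lies over a quasi-compact open subspace of $\PP^{\tor}$.
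\end{Lem}

\begin{proof}
Cover $X^{\tor}$ by finitely many small affinoids on which $\PP^{\tor}$ has a section. Over each, choose a log affinoid perfectoid $S_i$ covering the $K_0$-torsor. The construction above, applied to the section, gives $\xi_i\colon S_i\to\mc F$. A point in question differs from one of the sections by a point in the image of the difference map $S_i\times_{\Fl}S\to P^{\an}$. The source of this map is quasi-compact.
\end{proof}

\subsection{Parallel transport}\label{sub:transport}
Let $\mc U\subset\PP^{\tor}$ be a quasi-compact open subspace over $L$, with preimage $\mc U_\infty\subset\PP_\infty$. Derivations of affinoid algebras are bounded. So for a small ball $\mc B\subset\mf u^{\an}$, the series $\sum_\alpha s^\alpha\partial^\alpha/\alpha!$ defines an action $a\colon\mc U\times\mc B\to\mc U$ preserving the boundary divisor. Let $Y_{\mc B}$ be the diamond of triples $(z,s,z')\in\mc U_\infty\times\mc B\times\mc U_\infty$ such that $z'$ lies over $a(z,s)$.

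\begin{Prop}\label{Prop:transport}
For $\mc B$ small enough, there is $\beta\in G(\BB_e(Y_{\mc B}))$ with
\[
\xi(z')=\beta\,\xi(z)\,e^{s},\qquad \beta(z,0,z)=1,\qquad \beta(z,s,kz')=k\,\beta(z,s,z')\quad(k\in K_0).
\]
\end{Prop}

\begin{proof}
Integrating $\mc L_{\partial_v}\omega=-[v,\omega]$ gives $a^*\omega=\Ad(e^{-s})\omega+ds$. Hence
\[
\tau=a^*\phi\circ e^{-s}\circ\phi^{-1}\colon\ \mathrm{pr}_1^*V_{\dR}\to a^*V_{\dR}
\]
is horizontal on $\mc U\times\mc B$. By \eqref{eq:comp} it defines an isomorphism $\mathrm{pr}_1^*\mathbb V\otimes\BB\to a^*\mathbb V\otimes\BB$. This preserves the lattices $\mathbb M_0$ and induces $\tau$ on them modulo $t$. In the trivializations given by $z$ and $z'$ it is an element $\beta\in G(\BB)$ satisfying the three identities.

It remains to show that the matrix entries of $\beta$, for a closed embedding $G\subset\mathrm{SL}(V)$, lie in $\BB_e$. We may assume that $\mc U$ is affinoid and has a toric chart. Its Shilov boundary consists of finitely many points $x$. They lie off the boundary divisor and have discretely valued completed residue fields. Embed such a field in a complete discretely valued field $L'$ with perfect residue field.

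By pulling back \eqref{eq:comp}, the local system $\mc Hom(\mathrm{pr}_1^*\mathbb V,a^*\mathbb V)$ is de Rham on the ball $\mc B_{L'}$ above $x$. Moreover $\tau(0)$ is the identity. By Lemma \ref{Lem:Shimizu} we can shrink $\mc B$ so that $\beta$ has entries in $\BB_e$ at all geometric points above the finitely many $x$. These include all points above the Shilov boundary of $\mc U\times\mc B$. Now apply Lemma \ref{Lem:max} to a log affinoid perfectoid tower of finite Kummer \'etale covers of $\mc U\times\mc B$ which trivializes both $K_0$-torsors.
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic differential operators}\label{Sec:Operators}
We define the group $\tW$ in \S\ref{sub:group} and construct its action in \S\ref{sub:action}. In \S\ref{sub:proofA} we deduce Theorem \ref{ThmA}.

\subsection{The group \texorpdfstring{$\tW$}{W}}\label{sub:group}

\subsubsection{}
Choose a $\qp$-algebra section $\sigma\colon C\to\BB^+(C)$ of $\theta$. It exists by formal smoothness, and we do not ask it to be continuous. Put
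\[
\xi_0=\sigma(g_0)\mu(t)^{-1}.
\]
Let $Z\subset\PP_\infty$ be the part of $\xi^{-1}(\xi_0)$ above $X^\circ$. Since $\xi$ is a map of $P$-torsors, $Z\to\Ig$ is an isomorphism. We identify the two spaces. Define
\[
\tW=W(\BB_e)\cap\xi_0G^+\xi_0^{-1},\qquad \rho\colon\tW\to G^{\an},\quad \rho(h)=\theta(\xi_0^{-1}h\xi_0).
\]

\begin{Lem}\label{Lem:W}
We can write $\rho(h)=n(h)e^{-s(h)}$ with $n(h)\in N^{\an}$ and $s(h)\in\mf a^{\an}$, and the following hold.
\begin{enumerate}
\item The map $n$ is a homomorphism, and $s(hh')=\Ad(n(h')^{-1})s(h)+s(h')$.
\item The map $s\colon\tW\to\mf a^{\an}$ is a pro-\'etale torsor for left multiplication by $W(\qp)$.
\item For a ball $\mc A\subset\mf a^{\an}$ and all large compact open $J'\subset W(\qp)$, the map $J'\backslash\tW\to\mf a^{\an}$ has a section over $\mc A$ passing through $1$.
\item If $\lambda\in\mf w^*$ kills $[\mf w,\mf w]$, then $\chi_\lambda(h)=\Exp(t\lambda(\log h))$ is a character of $\tW$ with $\log\chi_\lambda=\gamma(\lambda)\circ s$.
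\end{enumerate}
\end{Lem}

\begin{proof}
View $\BB^+$ as a $C$-algebra through $\sigma$. Write $\Ad(g_0^{-1})\mf w_C=\mf a\oplus\mf n'$, so that $\mf n'$ projects isomorphically to $\Lie N\subset\mf m_\mu$. The map $\Ad\mu(t)$ is the identity on $\mf m_\mu$ and is multiplication by $t$ on $\mf u$. Hence, for $x\in\mf w\otimes\BB$, the element $\Ad(\xi_0^{-1})x$ is integral exactly when
\[
\Ad(g_0^{-1})x\in(\mf a\otimes t^{-1}\BB^+)\oplus(\mf n'\otimes\BB^+).
\]
Its reduction then lies in $\mf a\oplus\Lie N$, and it lies in $\Lie N$ exactly when $x\in\mf w\otimes\BB^+$. Exponentiating gives the decomposition of $\rho$, and hence (1). By \eqref{eq:fund} it also gives $\rho^{-1}(N)=\underline{W(\qp)}$.

For (2) it remains to prove surjectivity. Lift a section $s$ of $\mf a^{\an}$ to $\tilde s\in\mf a\otimes\BB^+$, and put $u=\xi_0e^{-\tilde s}\xi_0^{-1}=\exp(t^{-1}\iota\tilde s)\in W(\BB)$. By \eqref{eq:fund} and induction along a central series, locally $u=bh$ with $b\in W(\BB^+)$ and $h\in W(\BB_e)$. Then $h\in\tW$ and $s(h)=s$. The same factorization gives $\theta(t\lambda(\log h))=\lambda(\iota s)$, which proves (4).

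For (3), trivialize the torsor on a quasi-compact cover of $\mc A$. The resulting cocycle has compact image, and $W(\qp)$ is the increasing union of its compact open subgroups.
\end{proof}

\subsubsection{}\label{sss:D}
By the lemma, $\DD=J\backslash\tW$ is a rigid space, \'etale over $\mf a^{\an}$. Over a ball $\mc A$ it is a disjoint union of finite \'etale covers. For $J'\supset J$ as in (3), the preimage in $\DD$ of the section is an affinoid, finite \'etale over $\mc A$, whose fiber over $0$ is $J\backslash J'$. We call these affinoids \emph{standard}. Every quasi-compact subset of $\DD$ lies in one of them.

For $Q\in\Sym\mf a$, let $d_Q$ be the constant coefficient differential operator on $\DD$ in the coordinate $s$. By (1), right translation by a point $h$ of $\tW$ satisfies
\begin{equation}\label{eq:translate}
(d_QF)(\,\cdot\,h)=d_{\Ad(n(h))Q}\bigl(F(\,\cdot\,h)\bigr).
\end{equation}

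\subsection{Construction of the action}\label{sub:action}

\begin{Lem}\label{Lem:contract}
There are $k_m\in G(\qp)$ and $q_m\in M_\mu(C)$, for $m\ge0$, and a quasi-compact open $\mc U\subset\PP^{\tor}$ with the following properties. We have $\Ad(k_m)\to0$ on $\mf w$ and $\Ad(q_m)\to0$ on $\mf a$. Moreover $\mc U_\infty$ lies over $X^\circ$ and contains $k_mZq_m^{-1}$ for all $m$.
\end{Lem}

\begin{proof}
By the Borel--Tits theorem, $W\subset U_\nu$ for a cocharacter $\nu$ over $\qp$. The parabolics $P_\nu$ and $g_0P_\mu g_0^{-1}$ share a maximal torus. So we can write $g_0=u_0g_1u_1$ with $u_0\in U_\nu(C)$ and $u_1\in U_\mu(C)$, where $g_1^{-1}\nu g_1$ commutes with $\mu$. Put $k_m=\nu(p^m)$ and $q_m=g_1^{-1}k_mg_1$. Since $u_1$ acts trivially on $\mf u$, we have $\Ad(g_1)\mf a\subset\mf u_\nu$. This gives both contraction statements.

In $\mc F$ we have $\xi_0=\sigma(u_0g_1)\mu(t)^{-1}$, and therefore
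\[
k_m\xi_0q_m^{-1}=\nu(p^m)\sigma(u_0)\nu(p^m)^{-1}\cdot\sigma(g_1)\mu(t)^{-1}.
\]
The first factor is polynomial in $p^m$. So all these points lie in the image of a map $\underline{\zp}\times\Spa C\to\mc F$, and Lemma \ref{Lem:bounded} provides $\mc U$. If $X^\circ\ne X_\infty$, it comes from a quasi-compact open of $X_{K_0}$, and we intersect $\mc U$ with the preimage of that open.
\end{proof}

\subsubsection{}
Let $z\in Z(C')$ be a geometric point. A \emph{leaf} through $z$ is a $W(\qp)$-equivariant map $\tW_{C'}\to\PP_\infty$ sending $1$ to $z$, such that for every $K$ the induced morphism of rigid spaces
\[
(K\cap W(\qp))\backslash\tW_{C'}\to\PP_{K,C'}
\]
pulls $\omega$ back to $ds$. We define leaves over a ball $\mc A\subset\mf a^{\an}$ in the same way.

There is at most one leaf through $z$ over $\mc A$. Indeed, at level $K$ two leaves agree on the fiber $s=0$, by equivariance. They solve the same differential equation, so they agree on its formal neighborhood. Every connected component of the source is finite \'etale over $\mc A$, and so meets this fiber.

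\begin{Prop}\label{Prop:action}
There is a unique map $\Phi\colon\tW\times Z\to\PP_\infty$ such that $\Phi(\,\cdot\,,z)$ is a leaf through $z$ for every geometric point $z$. The formula
\[
h*z=\Phi(h,z)\,n(h)^{-1}
\]
defines an action of $\tW$ on $Z=\Ig$, which extends the Hecke action of $W(\qp)$.
\end{Prop}

\begin{proof}
Take $\mc U$ as in Lemma \ref{Lem:contract} and $\mc B$ as in Proposition \ref{Prop:transport}. Given a ball $\mc A$, choose $m$ with $\Ad(q_m)\mc A\subset\mc B$. Let $(h,z)$ be a point of $\tW\times Z$ with values in a perfectoid space, with $s(h)\in\mc A$. Put $z_m=k_mzq_m^{-1}$ and $s_m=\Ad(q_m)s(h)$. Choose locally a lift $z'\in\mc U_\infty$ of $a(z_m,s_m)$, and let $\beta=\beta(z_m,s_m,z')$. Since $h\xi_0e^{s(h)}=\xi_0n(h)$, we have
\[
\xi(z'q_m)=\beta k_m\xi_0e^{s(h)}=\beta k_mh^{-1}\cdot\xi_0n(h).
\]
Thus $\kappa=hk_m^{-1}\beta^{-1}\in G(\BB_e)$ carries a point of $\mc F$ to a point of $\mc F$. By \S\ref{sss:F}, it is a section of $\underline{G(\qp)}$. We set
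\[
\Phi(h,z)=\kappa z'q_m .
\]
Replacing $z'$ by $kz'$ replaces $\kappa$ by $\kappa k^{-1}$, so $\Phi$ is well defined. It is $W(\qp)$-equivariant in $h$ and lies over $X^\circ$. It satisfies $\Phi(1,z)=z$ and $\xi(\Phi(h,z))=\xi_0n(h)$.

Fix a geometric point $z$ and a level $K$. On the pro-\'etale cover of $\mc A_{C'}$ parametrizing pairs $(h,z')$, the coset $K\kappa$ is locally constant. So, \'etale locally, $\Phi(\,\cdot\,,z)$ is obtained from a lift of $s\mapsto a(z_m,\Ad(q_m)s)$ by applying $q_m$ and a fixed Hecke operator. The lift pulls $\omega$ back to $\Ad(q_m)ds$, so $\Phi(\,\cdot\,,z)$ pulls it back to $ds$. It is therefore a leaf over $\mc A$. By uniqueness of leaves, the maps for different $\mc A$ and $m$ glue.

We have shown that $h*z\in Z$. For a geometric point $(h',z)$, Lemma \ref{Lem:W}(1) shows that $h\mapsto\Phi(hh',z)n(h')^{-1}$ is a leaf through $h'*z$. So it equals $\Phi(h,h'*z)$, which says that $(hh')*z=h*(h'*z)$. Finally $w*z=wz\,n(w)^{-1}$ for $w\in W(\qp)$.
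\end{proof}

\subsubsection{}\label{sss:operators}
The last formula shows that $Z\to\PP_K/N$ factors through $J\backslash\Ig$ when $K\supset J$. This is the map used in the introduction.

For $f\in\ms V$, the function $f(h*z)$ lives on $\DD\times Z$. Let $\DD'$ be a standard affinoid and let $\delta\in\OO(\DD')^*$ be a continuous functional. By \S\ref{sss:diamonds} we can apply $\delta$ in the variable $h$. We get a function $\delta*f$ on $Z$, and for quasi-compact $Z_1\subset Z$ we have
\begin{equation}\label{eq:conv}
|\delta*f|_{Z_1}\le\|\delta\|\cdot|f|_{\DD'*Z_1}.
\end{equation}
Let $\delta_1$ denote evaluation at $1$, and for $D\in R$ put $Df=(\delta_1\circ d_D)*f$. By \eqref{eq:translate}, the operator $d_D$ commutes with right translations, so that
\[
(Df)(h*z)=d_D\bigl(f(\,\cdot*z)\bigr)(h).
\]
Hence $Df\in\ms V$, and we obtain a continuous algebra action of $R$ on $\ms V$.

Suppose that $f$ is restricted from an open subspace of $\PP_K/N$. Then $f(h*z)=f(\Phi(h,z))$, and a leaf intertwines $d_v$ with $\partial_v$. So $Df$ is the restriction of the algebraic Maass--Shimura derivative of $f$. This proves the first assertion of Theorem \ref{ThmB}.

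\subsection{The formal group}\label{sub:proofA}

\begin{proof}[Proof of Theorem \ref{ThmA}]
The map $\iota$ is equivariant for $W_C\to N$. So $\iota(\mf a^N)$ is the intersection of $\iota(\mf a)$ with the center of $\mf w_C$. It follows that $\mf c$ is central and that $\mf c_C\cap\iota(\mf a)=\iota(\mf a^N)$.

Put $T=\mf c\cap\log J$. Let $\tW^c\subset\tW$ be the central subgroup attached to $\exp\mf c$, and let $H=\exp(T)\backslash\tW^c$. By the proof of Lemma \ref{Lem:W}, the map $h\mapsto\Exp(t\log h)$ gives
\[
H\simeq\{x\in T\otimes_{\zp}\widehat{\mathbb G}_{m,\eta}:\log x\in\iota(\mf a^N)\},
\]
and $s$ identifies $\Lie H$ with $\mf a^N$. By \cite[Theorem B]{SW} and \cite{Fargues}, this is the generic fiber of the $p$-divisible group $\mc H$ over $\OO_C$ with Tate module $T$ and Hodge--Tate filtration $\iota(\mf a^N)$. It has no \'etale quotient, by minimality of $\mf c$, so it is a formal group.

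Since $\tW^c$ is central, $H$ acts on $J\backslash\Ig$. The derivative was computed in \S\ref{sss:operators}. It determines the Taylor expansions of all $f\in\ms A$ along the orbit of a geometric point. As $H$ is connected, it determines the orbit map by Lemma \ref{Lem:qaff}. This proves uniqueness.

Let $k\in G(\qp)$ fix $y$ and normalize $J$, and let $m\in M_\mu(C)$ be the image of $g_0^{-1}kg_0$. Then $k$ acts on $Z$ by $z\mapsto kzm^{-1}$. This map carries $\partial_v$ to $\partial_{\Ad(m)v}$, and $\iota\circ\Ad(m)=\Ad(k)\circ\iota$. Semilinearity now follows from uniqueness.

For (2), write $\mc H=\Spf\OO_C[[x_1,\dots,x_d]]$. If $f\in\ms V^\circ$, then $f(h*z)=\sum f_\alpha(z)x^\alpha$ is bounded by $1$ on the open unit polydisc. So $f_\alpha\in\ms V^\circ$, and we obtain a coaction $\ms V^\circ\to\ms V^\circ[[x_1,\dots,x_d]]$. As in \cite[\S5.1]{GHH}, it makes $\ms V^\circ$ a module over the continuous dual of $\OO(\mc H)$. This dual is $\OO(T_p\mc H^\vee)$ by \cite[Proposition 7.1.12]{Fourier}.
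\end{proof}

\section{Applying the orbit method}\label{Sec:Orbit}
In this section we split $\delta_1$ into pieces on which the operators $\bD$ are nearly scalar. We then prove parts (1) and (2) of Theorem \ref{ThmB}.

\subsection{Spectral radii of distributions}

\subsubsection{}
Let $\mc M=C[J\backslash W(\qp)]$ be the space of finitely supported measures on the fiber $s=0$ of $\DD$. It is a smooth right $W(\qp)$-module generated by $\delta_1$. Write $\ell e_J$ for the average of the right $J$-translates of $\ell\in\mc M$.

For a finite tuple $\bE$ in $\Sym\mf a$, let $r(\bE,\ell)$ be the infimum of the $\epsilon>0$ for which there are a constant $c$ and a standard affinoid $\DD'$ with
\begin{equation}\label{eq:radius}
|\ell(d_{\bE^\alpha}F)|\le c\,\epsilon^{|\alpha|}\,|F|_{\DD'}\qquad\text{for all }\alpha\text{ and all }F\in\OO(\DD').
\end{equation}
A subgroup $W'\subset W$ has its own objects $\mf a'\subset\mf a$ and $\mc M'\subset\mc M$, formed with $J\cap W'(\qp)$. Suppose that $\bE$ lies in $\Sym\mf a'$ and $\ell\in\mc M'$. By restricting functions, we see that $r(\bE,\ell)$ computed for $W$ is at most $r(\bE,\ell)$ computed for $W'$.

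\begin{Lem}\label{Lem:ideal}
Suppose that $\bE$ spans an $N$-stable subspace, and let $\bE'$ be a finite tuple in the ideal generated by $\bE$. There is a constant $b$ such that $r(\bE',\ell e_J)\le b\,r(\bE,\ell)$ for all $\ell\in\mc M$.
\end{Lem}

\begin{proof}
Choose a ball $\mc A_0$ over which $\DD$ has a section through $1$. Its preimage $\widetilde{\mc A}_0\subset\tW$ is a $J$-torsor over $\mc A_0$, so it is quasi-compact. For $h\in\widetilde{\mc A}_0(C)$, the matrix of $\Ad(n(h))$ on the span of $\bE$ is therefore bounded by some $b_1$.

Let $\ell=\sum c_w\delta_w$ satisfy \eqref{eq:radius}. Take a standard affinoid $\DD''\supset\DD'\cdot\widetilde{\mc A}_0$ and $F\in\OO(\DD'')$. Define $\overline F\in\OO(\mc A_0)$ by averaging $h\mapsto\sum c_wF(wjh)$ over $j\in J$. This is an average over a finite quotient of $J$ that depends only on $\ell$. The map $F\mapsto\overline F$ commutes with all $d_Q$, and $\overline F(0)=(\ell e_J)(F)$. Applying \eqref{eq:translate} and \eqref{eq:radius} to the functions $F(\,\cdot\,jh)$ gives
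\[
|d_{\bE^\alpha}\overline F|_{\mc A_0}\le c'(b_1\epsilon)^{|\alpha|}|F|_{\DD''}.
\]
Write $E'_i=\sum_jQ_{ij}E_j$, and let $b_2$ bound the norms of the $d_{Q_{ij}}$ on $\OO(\mc A_0)$. All the operators commute, so we may apply the factors $d_{Q_{ij}}$ last. We get
\[
|d_{\bE'^\alpha}\overline F(0)|\le c'(b_1b_2\epsilon)^{|\alpha|}|F|_{\DD''}.
\]
The constant $b=b_1b_2$ does not depend on $\ell$.
\end{proof}

\subsubsection{}
Let $\lambda\in\mf w^*$. Let $\mf w_0$ be a polarization at $\lambda$, that is, a subalgebra which is a maximal isotropic subspace for $\lambda([\,\cdot\,,\cdot\,])$. Put $W_0=\exp\mf w_0$. Then
\begin{equation}\label{eq:Puk}
W_0(C)\cdot\lambda=\lambda+\mf w_{0,C}^\perp,
\end{equation}
because the left side is closed, is contained in the right side, and has the same dimension. Lemma \ref{Lem:W}(4) gives a character $\chi_\lambda$ of $\tW_0$. Suppose that it is trivial on $J_0=J\cap W_0(\qp)$. For compact open $J'\subset W_0(\qp)$ containing $J_0$, put
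\[
\ell_{J'}=[J':J_0]^{-1}\sum_{w\in J_0\backslash J'}\chi_\lambda(w)^{-1}\delta_w\in\mc M .
\]

\begin{Lem}\label{Lem:polar}
If a finite tuple $\bE'$ in $\Sym\mf a$ vanishes on the orbit $N\cdot\gamma(\lambda)$, then $r(\bE',\ell_{J'}e_J)\to0$ as $J'$ increases to $W_0(\qp)$.
\end{Lem}

\begin{proof}
Choose a chain $W_0\subset W_1\subset\dots\subset W_k=W$ with each group normal in the next. Let $\mf a_i$, $N_i$ and $J_i$ be the objects attached to $W_i$. Let $I_i\subset\Sym\mf a_i$ be the ideal of the $N_i$-orbit of $\gamma(\lambda)|_{\mf a_i}$. We show by induction on $i$ that $r(\bE',\ell_{J'}e_{J_i})\to0$ for finite tuples $\bE'$ in $I_i$, where $r$ is computed for $W_i$.

The ideal $I_0$ is generated by $\bE=(v_j-\gamma(\lambda)(v_j))_j$, for a basis $(v_j)$ of $\mf a_0$. This tuple spans an $N_0$-stable subspace. Let $\mc A\subset\mf a_0^{\an}$ be the ball of radius $1/\epsilon$. Take $J'$ large enough to define a standard affinoid $\DD'$ over $\mc A$. For $F\in\OO(\DD')$, let $F_1\in\OO(\mc A)$ be the normalized trace of $\chi_\lambda^{-1}F$. Lemma \ref{Lem:W}(4) gives $\ell_{J'}(d_{\bE^\alpha}F)=(d_{v^\alpha}F_1)(0)$. By the Cauchy inequality, $r(\bE,\ell_{J'})\le\epsilon$. Lemma \ref{Lem:ideal} now settles the case $i=0$.

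For the inductive step, consider the $W_{i+1}(C)$-orbit of $\lambda|_{\mf w_{i+1}}$. By \eqref{eq:Puk} it contains $\lambda+\mf w_{i,C}^\perp$. As $\mf w_i$ is an ideal of $\mf w_{i+1}$, the orbit is stable under translation by $\mf w_{i,C}^\perp$. Since $\mf a_{i+1}/\mf a_i$ injects into $(\mf w_{i+1}/\mf w_i)_C$, the image of the orbit in $\mf a_{i+1}^*$ is stable under translation by $\mf a_i^\perp$. Hence $I_{i+1}$ is generated by $I_{i+1}\cap\Sym\mf a_i$.

This intersection is $N_{i+1}$-stable and is contained in $I_i$. Choose in it generators $\bE$ of $I_{i+1}$ spanning an $N_{i+1}$-stable subspace. By induction $r(\bE,\ell_{J'}e_{J_i})\to0$, and Lemma \ref{Lem:ideal} for $W_{i+1}$ completes the step.
\end{proof}

\subsubsection{}
Let $\bD$ and $\Sigma$ be as in Theorem \ref{ThmB}, and fix $\epsilon\in p^{\mathbb Z}$. For $x\in\Sigma$ put
\[
\mc M_x=\{\ell\in\mc M: r(\bD-x,\ell)<\epsilon\}.
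\]
This is a $W(\qp)$-submodule, because the $d_{D_i}$ commute with right translations.

\begin{Prop}\label{Prop:decomp}
We have $\mc M=\sum_{x\in\Sigma}\mc M_x$.
\end{Prop}

\begin{proof}
Otherwise the cyclic module $\mc M$ has an irreducible quotient $\pi$ in which every $\mc M_x$ dies. Let $v_0\neq0$ be the image of $\delta_1$. Choose an abstract field isomorphism $C\simeq\mathbb C$. By Kirillov's classification for smooth representations \cite[\S3]{Matringe}, every irreducible smooth representation of $W(\qp)$ is unitarizable, and is induced from the character $\chi_\lambda$ of a polarization $W_0(\qp)$.

In the induced model, evaluate at a point where $v_0$ is nonzero. After conjugating $(\lambda,W_0)$, this gives a functional on $\pi$ which transforms under $W_0(\qp)$ by $\chi_\lambda$ and is nonzero on $v_0$. It follows that $\chi_\lambda$ is trivial on $J_0$, and that $v_0\ell_{J'}\ne0$ for all $J'$. The vector $v_0\ell_{J'}$ is the orthogonal projection of $v_0$ to an eigenspace of $J'$. Therefore
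\[
\langle v_0\ell_{J'}e_J,v_0\rangle=\langle v_0\ell_{J'},v_0\rangle=\|v_0\ell_{J'}\|^2\neq0 ,
\]
and $\ell_{J'}e_J$ has nonzero image in $\pi$.

On the other hand $\lambda(\mf w_0\cap\Lambda)\subset\zp$, so $\lambda+\mf w_0^\perp$ meets $\Lambda^*$. By \eqref{eq:Puk}, the point $x=\bD(\gamma(\lambda))$ lies in $\Sigma$. By Lemma \ref{Lem:polar}, we have $\ell_{J'}e_J\in\mc M_x$ for large $J'$. This is a contradiction.
\end{proof}

\subsection{Interpolation}\label{sub:interp}
Let $\Sigma_\epsilon$ be the finite union of the closed polydiscs of radius $\epsilon$ centered in $\Sigma$, so that $\OO^{\la}(\Sigma)=\varinjlim\OO(\Sigma_\epsilon)$. Polynomials are dense in $\OO(\Sigma_\epsilon)$. In one variable this is Runge's theorem. In general $\Sigma_\epsilon$ is a union of components of the product of its coordinate projections.

By Proposition \ref{Prop:decomp}, we can write $\delta_1=\sum_j\ell_j$ as a finite sum with $\ell_j\in\mc M_{x_j}$. For $\psi\in\OO(\Sigma_\epsilon)$, let $a_{j,\alpha}$ be its Taylor coefficients at $x_j$. They satisfy $|a_{j,\alpha}|\epsilon^{|\alpha|}\le|\psi|_{\Sigma_\epsilon}$. So there are $c$ and a standard affinoid $\DD'$, both independent of $\psi$, such that
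\begin{equation}\label{eq:estimate}
\delta_\psi:=\sum_{j,\alpha}a_{j,\alpha}\,\ell_j\circ d_{(\bD-x_j)^\alpha}\ \in\OO(\DD')^*,\qquad\|\delta_\psi\|\le c\,|\psi|_{\Sigma_\epsilon}.
\end{equation}
If $\psi$ is a polynomial, then $\delta_\psi=\delta_1\circ d_{\psi(\bD)}$.

\begin{proof}[Proof of Theorem \ref{ThmB}(1) and (2)]
Put $\psi\cdot f=\delta_\psi*f$. By \eqref{eq:conv} and \eqref{eq:estimate}, this is continuous in $(\psi,f)\in\OO(\Sigma_\epsilon)\times\ms V$. It extends the action of polynomials. By density it preserves $\ms V$, is multiplicative, is independent of $\epsilon$, and is unique. This proves (1).

If $\psi$ is locally constant, then $\delta_\psi=\sum_j\psi(x_j)\ell_j$ lies in $\mc M$. It is right $J$-invariant, being a limit of such functionals. So $\psi$ acts by a Hecke operator.

Suppose that $J=\exp\Lambda$ and that $\psi(x)\ne0$, where $x=\bD(\gamma(\lambda))$ with $\lambda\in\Lambda^*$. Choose a polarization at $\lambda$. Then $\chi_\lambda$ is trivial on $J_0$. For large $J'$, the measure $\ell=\ell_{J'}e_J=\sum c_w\delta_w$ lies in $\mc M_x$. It is nonzero, since $c_1=[J':J_0]^{-1}$. Let $\psi_n\to\psi$ be polynomials. Then $\ell\circ d_{\psi_n(\bD)}$ tends both to $\psi(x)\ell$ and to $\sum c_w\,\delta_\psi w$. Hence $\delta_\psi\neq0$.

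Finally, $W(\qp)$ acts freely on $X_\infty$, because its compact subgroups do. So for a geometric point $z$ of $\Ig$, the points $w*z$ with $w$ in the support of $\delta_\psi$ are distinct in $\PP_K/N$ for small $K\supset J$. By Lemma \ref{Lem:qaff}, some $f\in\ms A$ has $(\delta_\psi*f)(z)\ne0$.
\end{proof}

\section{Near overconvergence}\label{Sec:NOC}
We spread out the map $\Phi$ to neighborhoods of $\Ig$ and apply \eqref{eq:estimate} again.

\subsection{Nearly overconvergent forms}
By a \emph{compact piece} of $Z$ we mean the closure of a quasi-compact open subset. Such a set is quasi-compact and stable under generalization. For $K\supset J$ put
\[
\ms N_K^\dagger=\varprojlim_{Z_1}\ \varinjlim_U\ \OO(U).
\]
Here $Z_1$ runs over the compact pieces, and $U$ runs over the quasi-compact opens of $\PP_K/N$ containing the image of $Z_1$. Closures are taken in $\PP_\infty$. If $\Ig$ is quasi-compact, the inverse limit disappears and this is the definition of \cite[\S6.4]{GHH}.

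The map $\Phi$ is defined on $\tW\times Z_1$ even when $X^\circ$ is not closed, by Proposition \ref{Prop:action} for $X_\infty$ in place of $X^\circ$. In the next proof we accordingly take $\mc U$ and $\mc B$ for $X_\infty$.

\begin{Prop}\label{Prop:spread}
Let $\DD'$ be a standard affinoid. Let $Z_1$ and $Z_2$ be compact pieces such that $\DD'*Z_1$ lies in the image of $Z_2$ modulo $J$. Let $U\subset\PP_K/N$ be an open containing the image of $Z_2$. Then there are a level $K''\subset K$, a quasi-compact open $U'\subset\PP_{K''}$ containing the image of $Z_1$, and a morphism $\Phi'\colon\DD'\times U'\to U$, such that
\[
(Df)|_{U'}=\bigl((\delta_1\circ d_D)\otimes1\bigr)(\Phi'^*f)\qquad\text{for all }D\in R,\ f\in\OO(U).
\]
\end{Prop}

\begin{proof}
Let $\DD'$ be defined by $\mc A$ and $J'$. Choose $m$ with $\Ad(q_m)\mc A\subset\mc B$ and $J'\subset K_m:=k_m^{-1}K_0k_m$. The open subspace $\mc U_m=k_m^{-1}\mc Uq_m$ of $\PP_{K_m}$ contains the image of $Z_1$. On it the flow of $\mf a$ converges over all of $\mc A$, being given by
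\[
a_m(z,s)=k_m^{-1}\,a(k_mzq_m^{-1},\Ad(q_m)s)\,q_m .
\]
At level $K_m$ we have $\Phi(h,z)=a_m(z,s(h))$ on $\DD'\times Z_1$. Indeed, at a geometric point $z$ both sides factor through $\mc A$, send $0$ to $z$, and pull $\omega$ back to $ds$.

Put $K'=K\cap K_m$, which contains $J$. Then $\Phi\colon\DD'\times Z_1\to\PP_{K'}$ lifts $a_m$ along the finite \'etale map $\PP_{K'}\to\PP_{K_m}$. Now $Z_1$ is the cofiltered limit of the quasi-compact opens $U'\subset\PP_{K''}$ containing its image, for varying $K''$. Sections of finite \'etale covers over such a limit descend uniquely to a finite stage \cite[Proposition 11.23]{Diamonds}. So $\Phi$ comes from a lift $\DD'\times U'\to\PP_{K'}$ of $a_m$.

After shrinking $U'$, this lift is the projection on $\{1\}\times U'$. By quasi-compactness we may also assume that it lands above $U$. It intertwines $d_v$ with $\partial_v$ for $v\in\mf a$, because it lifts the flow. Its composite with the projection to $U$ is the required map.
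\end{proof}

\subsection{Extending the action}

\begin{proof}[Proof of Theorem \ref{ThmB}(3)]
Fix $\epsilon$, and let $\DD'$ be as in \eqref{eq:estimate}. Given $Z_1$, choose $Z_2$ as in Proposition \ref{Prop:spread}, which is possible by quasi-compactness. Given a quasi-compact $U$, let $U''\subset U$ be the image of $U'$. It is a quasi-compact open containing the image of $Z_1$, because smooth maps are open. The proposition and \eqref{eq:estimate} give
\[
|\psi(\bD)f|_{U''}\le c\,|\psi|_{\Sigma_\epsilon}\,|f|_U
\]
for all polynomials $\psi$ and all $f\in\OO(U)$.

So the action of polynomials extends uniquely to a bounded bilinear map $\OO(\Sigma_\epsilon)\times\OO(U)\to\OO(U'')$. By uniqueness these maps are compatible as $\epsilon$, $Z_1$ and $U$ vary, and they are compatible with restriction to $\ms V$. Applying the estimate twice shows that multiplicativity passes to the limit.
\end{proof}

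\section{Optimality}\label{Sec:Optimal}
We determine the tangent directions of discs with monodromy in $J$, and deduce Theorem \ref{ThmC}.

\subsection{Discs with unipotent monodromy}

\begin{Prop}\label{Prop:disc}
Let $z\in Z(C')$. Let $\Delta\to J\backslash X_\infty$ be a map from a closed disc over $C'$ which sends $0$ to the image of $z$. Use the frame $z$ to identify the tangent space of $X_{K_0}$ with $(\mf g/\mf p)_{C'}=\mf u_{C'}$. Then the tangent vector of $\Delta$ at $0$ lies in $\mf a_{C'}$.
\end{Prop}

\begin{proof}
The map $\mc B_{C'}\to X_{K_0,C'}$ induced by $a(z,\cdot\,)$ is \'etale at $0$. After shrinking $\Delta$, the map $\Delta\to X_{K_0}$ therefore lifts to $s\colon\Delta\to\mc B_{C'}$ with $s(0)=0$. We will show that $s$ takes values in $\mf a$.

On the $J$-torsor over $\Delta$ we get a point $z'$ of $\mc U_\infty$ above $a(z,s)$. The element $\beta=\beta(z,s,z')$ is $J$-equivariant. Since $W$ is unipotent, it is the stabilizer of a vector $e$ in some representation $V$ of $G$. Then $\beta^{-1}e$ is $J$-invariant, so it lies in $V\otimes H^0(\Delta,\BB)$.

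We claim that $H^0(\Delta,\BB)=\BB(C')$. The extension $\BB^+/t^2$ has a connecting map $\OO(\Delta)\to H^1(\Delta,\OO(1))=\Omega^1(\Delta)$. It sends a unit $u$ to $u$ times its Kummer class, that is, to $\pm du$, by \cite[Proposition 3.23, Lemma 3.24]{Survey}. Units span $\OO(\Delta)$, so the connecting map is $\pm d$. The leading coefficient of a section of $\BB$ is therefore constant. The claim follows by successive subtraction.

Evaluating at $0$ now gives $\beta^{-1}e=e$. Fix a $C'$-point of $\Delta$, and put $x=\Ad(g_0)s\in\mf g_{C'}$. Extend $\sigma$ to $C'$, so that $\BB^+(C')=C'[[t]]$. The point
\[
\xi(z')=\beta\xi_0e^s=\beta\exp(x/t)\,\xi_0
\]
lies in $\mc F$, so $\beta\exp(x/t)\in G^+$. Hence $\exp(-x/t)e=\exp(-x/t)\beta^{-1}e$ has no pole. Its coefficient of $t^{-1}$ is $-xe$. Thus $xe=0$, so that $x\in\mf w_{C'}$ and $s\in\mf a_{C'}$.
\end{proof}

\subsection{The converse theorem}

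\begin{proof}[Proof of Theorem \ref{ThmC}]
Fix a geometric point $z\in Z(C')$. For (1), choose a disc in the group which is tangent at the identity to the given element, and apply it to $z$. By Lemma \ref{Lem:qaff}, the resulting disc has tangent vector $v$ in $\PP_{K_0}/N$. Proposition \ref{Prop:disc} gives $v\in\mf a$.

For (2), the elements of $R$ are bounded by \eqref{eq:conv}. For the converse, first let $\eta$ be any algebraic vector field on some $\PP_K/N$ which is bounded on $\ms A$. The series $f\mapsto\sum_k(\eta^kf)(z)\,T^k/k!$ defines a ring map $\ms A\to\OO(\Delta)$, for a disc $\Delta$ that does not depend on the level of $f$.

By Lemma \ref{Lem:qaff}, there is a function $f_0$ on $\PP_K/N$ whose nonvanishing locus is an affine neighborhood of $z$. Its nonvanishing locus at each higher level is affine as well. Shrink $\Delta$ so that $f_0$ becomes a unit. We then get compatible maps $\Delta\to\PP_{K'}/N$ for all $J\subset K'\subset K$, and hence a map $\Delta\to J\backslash X_\infty$. By Proposition \ref{Prop:disc}, the image of $\eta(z)$ in $(\mf g/\mf p)_{C'}$ lies in $\mf a_{C'}$.

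Now let $D\in(\Sym\mf u)^N$ be bounded, of degree $d\ge1$, with leading term $D_d$. Multiplication by an element of $\ms A$ is bounded, because $\Ig$ is quasi-compact. So for $f_1,\dots,f_{d-1}\in\ms A$, the iterated commutator
\[
[\cdots[D,f_1],\dots,f_{d-1}]
\]
is a bounded differential operator of order at most one. Subtracting its value on $1$ leaves a bounded vector field $\eta$. The vector $\eta(z)$ is the contraction of $D_d$ with the covectors $df_i(z)|_{\mf u}$.

By Lemma \ref{Lem:qaff}, such covectors span $\mf u_{C'}^*$. Hence every $(d-1)$-fold contraction of $D_d$ lies in $\mf a_{C'}$. In characteristic zero this forces $D_d\in\Sym^d\mf a$. As $D_d$ is $N$-invariant, it lies in $R$. Then $D-D_d$ is bounded and has smaller degree, and we conclude by induction on $d$.
\end{proof}

\end{document}
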